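# Kesten's theorem for arbitrary random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the stationary solution of $X_t=A_tX_{t-1}+B_t$ in $\mathbb R^d$, with Kesten index $\alpha$. For $\alpha>2$ we prove that $\mathbb P(|X|>x)\asymp x^{-\alpha}(\log x)^\beta$, with an explicit $\beta\in\mathbb N+\frac\alpha2\mathbb N$. No positivity, invertibility, irreducibility, proximality or density is assumed. In the non-arithmetic case we obtain exact asymptotics and joint regular variation of $(X_t)$. The same holds for every $\alpha>0$ under a non-resonance condition that all irreducible systems satisfy. For every $\alpha<2$ we construct a bounded, non-arithmetic system whose solution is not regularly varying.

## 1. Introduction

Basrak and Segers [2] showed that the extremes of a jointly regularly varying time series are described by its tail process. A basic example is the recursion
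$$X_t=A_tX_{t-1}+B_t,$$
where the $(A_t,B_t)$ are i.i.d. copies of $(A,B)\in\mathbb R^{d\times d}\times\mathbb R^d$. We ask when its stationary solution is regularly varying, and what its tail is.

Put $\Pi_n=A_n\cdots A_1$ and $\kappa(p)=\lim_n(\mathbb E\|\Pi_n\|^p)^{1/n}$. We use two hypotheses.

* **(H1)** For some $\alpha,\varepsilon_0>0$ we have $\mathbb E\|A\|^{\alpha+\varepsilon_0}+\mathbb E|B|^{\alpha+\varepsilon_0}<\infty$, $\kappa(\alpha)=1$, and $\kappa(p)<1$ for $0<p<\alpha$.
* **(H2)** The solution $X=\sum_{n\ge0}A_1\cdots A_nB_{n+1}$ is not concentrated on a proper affine subspace.

Under (H1), $\mathbb E|X|^p<\infty$ for $p<\alpha$. If (H2) fails, one should first restrict the recursion to the affine hull of the support of $X$.

### Previous results

Pareto tails were obtained in the following cases, in some of them under slightly weaker moment conditions:

* primitive nonnegative matrices, by Kesten [11];
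* $d=1$, by Kesten [11] and Goldie [8];
* invertible matrices with a density condition, by Kesten [11] and Alsmeyer–Mentemeier [1];
* similarities, by Buraczewski, Damek, Guivarc'h, Hulanicki and Urban [4];
* invertible, strongly irreducible and proximal systems, by Guivarc'h and Le Page [9].

Much less is known for reducible systems. Matsui and Świątkowski [12] treated nonnegative triangular matrices whose diagonal entries have distinct indices. For repeated indices they conjectured a slowly varying correction and asked for its form. Damek–Zienkiewicz [6] and Damek–Matsui [5] found the corrections $\log x$, $(\log x)^{\alpha/2}$ and $(\log x)^\alpha$ for $2\times2$ triangular matrices. In higher dimension, [5] reports only upper and lower bounds that differ by a power of $\log x$.

### Definitions

Let $\Gamma$ be the semigroup generated by $I$ and the support of $A$, and let $\mathcal A$ be its linear span. Choose a basis in which $\mathcal A$ is block triangular with irreducible diagonal blocks $S_i$.

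A block is *critical* if $(\mathbb E\|S_i(\Pi_n)\|^\alpha)^{1/n}\to1$, and *subcritical* otherwise. Two critical blocks have the same *type* if $\|S_i(g)\|\asymp\|S_j(g)\|$ uniformly in $g\in\Gamma$. Let $S_\tau$ be the direct sum of the blocks of type $\tau$. Put $S=\bigoplus_\tau S_\tau$ and $s(g)=\|S(g)\|$.

Draw an arrow $j\to i$ if the $(i,j)$ block of $A$ is not a.s. zero. The system is **non-resonant** if no directed path joins two distinct critical blocks of the same type. Irreducible and completely reducible systems are non-resonant.

Call $\lambda>0$ a *$\tau$-ratio* if for each $\varepsilon>0$ there are $g,g'\in\Gamma$ with
$$\|S_\tau(g')-\lambda S_\tau(g)\|<\varepsilon\|S_\tau(g)\|.$$
The system is **non-arithmetic** if, for each $\tau$, the $\tau$-ratios generate a dense subgroup of $(0,\infty)$. For $d=1$ this is the usual condition. If $S_\tau(g)$ has a simple dominant eigenvalue $\mu$, then $\mu^2$ is a $\tau$-ratio (compare $g^{n+2}$ with $g^n$). So the condition holds for Kesten's nonnegative matrices and in [9]. It also holds whenever the support of $A$ is a cone, for instance for any centred Gaussian $A$.

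Let $\mathcal R=\ker S$. Let $\mathcal N$ be the ideal of elements of $\mathcal A$ whose subcritical diagonal blocks vanish. The powers of $\mathcal N$ stabilize at an ideal $\mathcal K=\mathcal K^2$. Put
$$\mathcal J=\mathcal K\mathcal R\mathcal K .$$
This ideal is strictly block triangular, hence nilpotent. For an ideal $\mathcal I$ write $|g|_{\mathcal I}=\operatorname{dist}(g,\mathcal I)$. If $\alpha>2$ and $j\ge1$, let $\mathcal G_j$ be the smallest ideal $\mathcal I$ such that
$$\mathbb E\,s(\Pi_n)^{\alpha-2}|\Pi_n|_{\mathcal I}^2=O(n^{j-1}).$$
It exists because this property is stable under intersections.

The *generators* are $\mathcal J$, with weight $1/\alpha$, and, in the resonant case only, the $\mathcal G_j$, with weight $j/2$. Let $\bar w$ be the largest total weight of a nonzero product of generators, the empty product having weight $0$. Set
$$\beta=\alpha\bar w\in\mathbb N+\tfrac\alpha2\mathbb N,\qquad \mathbb N=\{0,1,\dots\}.$$
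In the non-resonant case, $\beta=\max\{k:\mathcal J^k\ne0\}$. In the completely reducible case, $\beta=0$.

### Results

**Theorem 1.** *Assume (H1) and (H2). Assume that $\alpha>2$ or that the system is non-resonant.*

*(a) As $x\to\infty$, $\ \mathbb P(|X|>x)\asymp x^{-\alpha}(\log x)^\beta$.*

*(b) If the system is non-arithmetic, there is a nonzero measure $\nu$, homogeneous of order $-\alpha$, such that*
$$x^\alpha(\log x)^{-\beta}\,\mathbb P(X/x\in\cdot)\to\nu$$
*weakly outside each ball centred at $0$. The stationary series $(X_t)$ is jointly regularly varying. Its spectral process is $\Theta_t=A_t\cdots A_1\Theta_0$ for $t\geq0$, with $\Theta_0$ independent of $(A_t)_{t\ge1}$.*

We deduce this from a renewal theorem. Call a continuous function $g$ *admissible* if $|g(v)|\le C\min(|v|^{\alpha+\eta},|v|^{\alpha-\eta})$ for some $\eta>0$.

**Theorem 2.** *Assume (H1). Assume that $\alpha>2$ or that the system is non-resonant. Then, for any norm on $\mathcal A$,*
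$$R(x):=\sum_{n\ge0}\mathbb P(|\Pi_n|>x)\asymp x^{-\alpha}(\log x)^\beta .$$
*In the non-arithmetic case there is a measure $\Lambda_*$ on $\mathcal A\setminus\{0\}$, homogeneous of order $-\alpha$, such that for all admissible $g$,*
$$x^\alpha(\log x)^{-\beta}\sum_{n\ge0}\mathbb Eg(\Pi_n/x)\to\int g\,d\Lambda_*.$$

The threshold $2$ cannot be lowered.

**Theorem 3.** *For each $\alpha\in(0,2)$ there is a non-arithmetic system of bounded, invertible, triangular $3\times3$ matrices, satisfying (H1) and (H2), for which $X$ is not regularly varying. There is also such a $2\times2$ system for which Theorem 1(a) fails for every real $\beta$.*

The resonant case with $\alpha=2$ is not decided here.

The main step is a scaling limit for the matrix products, taken in a graded version of $\mathcal A$ (Sections 2–4). Sections 5 and 6 turn it into Theorem 2. We use several classical ideas: quasi-multiplicativity [7], elements of minimal rank [3], Le Page's transfer operators (see [9]), Lindeberg's replacement method, the Choquet–Deny maximum principle, perturbed test functions, and Goldie's implicit renewal argument [8].

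## 2. Bounded modules

Throughout, (H1) holds and $\gamma=\min(1,\alpha/2)$. In products of random matrices or algebra elements, distinct factors are independent.

**$\alpha$-laws.** For a finite-dimensional space $V$, let $C_\alpha(V)$ be the space of continuous, positively $\alpha$-homogeneous functions, with the supremum norm on the unit sphere. Call $f$ *Hölder* if
$$|f(x)-f(y)|\le C|x-y|^\gamma(|x|+|y|)^{\alpha-\gamma}.\tag{2.1}$$
Hölder functions are dense in $C_\alpha(V)$.

The *$\alpha$-law* of a random vector $Z\in L^\alpha$ is the functional $f\mapsto\mathbb Ef(Z)$ on $C_\alpha(V)$. It is a finite measure on the sphere, and every such measure arises in this way. We write $\simeq$ for equality and $\Rightarrow$ for weak convergence of $\alpha$-laws. We write $\operatorname{supp}Z$ for the cone over the support of this measure, including $0$.

Families bounded in $L^\alpha$ are relatively compact, and perturbations that vanish in $L^\alpha$ do not change limits. Both $\simeq$ and $\Rightarrow$ are preserved by multilinear maps of independent vectors.

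**Poisson time.** Let $N_t$ be an independent unit Poisson process and put $G_t=\Pi_{N_t}$. For $t\ge1$,
$$|\mathbb Ef(AG_t)-\mathbb Ef(G_t)|\le Ct^{-1/2}\sup_{u\le3t}\mathbb E|f(G_u)|,\tag{2.2}$$
and the same holds with $G_tA$. Indeed, the difference equals $\mathbb E[f(G_t)(N_t/t-1)]$. Moreover $|N_t/t-1|\le t^{-1/2}\sum_\pm e^{\pm(N_t-t)/\sqrt t}$. Up to bounded factors, these two exponentials are the densities that change the Poisson parameter to $te^{\pm1/\sqrt t}$.

**Modules.** A module is a finite-dimensional left $\mathcal A$-module $V$, and $\|\cdot\|_V$ is the operator norm on it. Its composition factors are isomorphic to blocks $S_i$. Call $V$ *bounded* if $\sup_t\mathbb E\|G_t\|_V^\alpha<\infty$.

The *path expansion* writes a block of a product of block triangular matrices as a sum over directed paths and over the times of their off-diagonal steps.

**Lemma 2.1.** *(a) For a critical block, $1\le\mathbb E\|S_i(\Pi_n)\|^\alpha\le C$.*

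*(b) $\mathbb E\|G_t\|_V^\alpha\to0$ if and only if $\mathcal KV=0$. In that case $\mathbb E\|\Pi_n\|_V^\alpha$ decays exponentially.*

*(c) If $\mathcal JV=0$, then*
$$\|\Pi_n\|_V\le\sum_{p+q\le n}\xi_p\,s(A_{n-p}\cdots A_{q+1})\,\xi'_q .\tag{2.3}$$
*Here $\xi_p$ depends on the last $p$ factors, $\xi_q'$ depends on the first $q$, and their $\alpha$-th moments decay exponentially in $p$ and $q$. In particular $\sup_n\mathbb E\|\Pi_n\|_V^\alpha<\infty$.*

*Proof.* (a) The sequence $a_n=\mathbb E\|S_i(\Pi_n)\|^\alpha$ is submultiplicative, so $a_n\ge1$. By irreducibility and compactness,
$$\sum_{k\le d^2}\mathbb E\|xS_i(\Pi_k)y\|^\alpha\ge c\|x\|^\alpha\|y\|^\alpha$$
for all square matrices $x,y$. Hence $a_{n+m}\ge c'a_na_m$. Since $a_n^{1/n}\to1$, this forces $c'a_n\le1$.

(b) Non-isomorphic simple modules have comaximal annihilators. So $\mathcal NU=U$, and hence $\mathcal KU=U$, for every critical simple module $U$. Thus $\mathcal KV=0$ exactly when all composition factors of $V$ are subcritical. Now use (a) and the path expansion.

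(c) Consider $V\supset\mathcal KV\supset\mathcal R\mathcal KV\supset0$. The two outer quotients are killed by $\mathcal K$. The middle one is killed by $\mathcal R$, so $g$ acts on it with norm at most $Cs(g)$. The path expansion gives (2.3). ∎

By Hölder's inequality, $\mathcal G_j\subset\mathcal J$. The path expansion shows that $\mathbb E\|\Pi_n\|^\alpha$ grows at most polynomially, so $\mathcal G_j=0$ for large $j$. Thus $\bar w<\infty$.

**Lemma 2.2.** *On a bounded module $V$ we have $G_t\Rightarrow\Sigma$ in $\operatorname{End}V$, where $\Sigma\simeq A\Sigma\simeq\Sigma A\simeq\Sigma\Sigma'$. The span of $\operatorname{supp}\Sigma$ is the image of $\mathcal K$.*

*Proof.* By (2.2), each limit point $\Sigma$ satisfies $A\Sigma\simeq\Sigma\simeq\Sigma A$. Hence $G_t\Sigma\simeq\Sigma\simeq\Sigma G_t$. Any two limit points therefore satisfy $\Sigma\simeq\Sigma\Sigma'\simeq\Sigma'$.

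By invariance, the span of the support is an ideal. It is the smallest ideal modulo which $G_t\to0$ in $L^\alpha$. Apply Lemma 2.1(b). ∎

**Lemma 2.3.** *Let $U$ be a bounded module in which $\mathcal Ku=0$ implies $u=0$. Put $e(u)=\mathbb E|\Sigma u|^\alpha$, which is positive for $u\ne0$. Let $y\in\operatorname{supp}\Sigma$, and let $g$ lie in the closure of $\mathbb R_+\Gamma$ in $\operatorname{End}U$.*

*(a) There is $c\ge0$ such that $e(gu)=c\,e(u)$ for all $u\in yU$.*

*(b) If $gy\ne0$, $u\in yU$ and $U'$ is a submodule, then $gu\in U'$ if and only if $u\in U'$.*

*Proof.* Suppose that $f_1,f_2\in C_\alpha(\operatorname{End}U)$ are nonnegative and satisfy $\mathbb Ef_i(\Pi_ny)\le f_i(y)$ for all $y$. By Cauchy–Schwarz, so does $\sqrt{f_1f_2}$. Since $\Pi_n\Sigma\simeq\Sigma$, all three inequalities are equalities on $\operatorname{supp}\Sigma$. There,
$$\mathbb E\Big(\sqrt{f_1(\Pi_ny)f_2(y)}-\sqrt{f_2(\Pi_ny)f_1(y)}\Big)^2=0 .$$
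So $f_1(gy)f_2(y)=f_2(gy)f_1(y)$ for $g\in\Gamma$. By continuity and homogeneity this holds for all $g$ as in the statement.

We have $\mathbb Ee(\Pi_nu)=e(u)$. For (a), take $f_i(y)=e(yv_i)$. For (b), take $f_1(y)=e(yv)$ and $f_2(y)=\inf_{u'\in U'}e(yv+u')$. ∎

**Lemma 2.4.** *Every bounded module is killed by $\mathcal J$.*

*Proof.* Let $V$ be bounded and put $U=\mathcal KV/\{v\in\mathcal KV:\mathcal Kv=0\}$. Since $\mathcal K\mathcal J\mathcal K=\mathcal J$, it suffices to prove $\mathcal K\mathcal J\mathcal KU=0$. By Lemma 2.2, we must show that $x\rho y=0$ on $U$ for $x,y\in\operatorname{supp}\Sigma$ and $\rho\in\mathcal J$.

As $\mathcal K^2=\mathcal K$, Lemma 2.3 applies to $U$. It also applies to the dual of $U$, for the transposed matrices.

We may assume that $xg_0y\ne0$ for some $g_0\in\Gamma$. By Lemma 2.3(a) and its dual, $x$, $y$ and $xg_0y$ have equal rank. So $u_0=xg_0|_{yU}$ is a bijection onto $xU$. By Lemma 2.3(b), it maps $yU\cap\mathcal J^kU$ onto $xU\cap\mathcal J^kU$.

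Let $O$ be the compact group of linear maps of $yU$ that preserve $e$ and the flag $(yU\cap\mathcal J^kU)_k$. For $g\in\Gamma$, the map $u_0^{-1}xg|_{yU}$ is a multiple of an element of $O$. So $u_0^{-1}x\rho|_{yU}$ lies in the span of $O$, and it preserves an $O$-invariant splitting of the flag. But it maps each member of the flag into the next one. Hence it is zero. ∎

From now on, $\Sigma$ denotes the limit of $G_t$ in the algebra $\mathcal B=\mathcal A/\mathcal J$.

Let $\bar\Gamma_\tau$ be the closure of $\mathbb R_+S_\tau(\Gamma)$. All blocks of a nonzero element of $\bar\Gamma_\tau$ are nonzero. By irreducibility,
$$z,z'\in\bar\Gamma_\tau\setminus\{0\}\quad\Longrightarrow\quad zS_\tau(g)z'\ne0\ \text{ for some }g\in\Gamma.\tag{2.4}$$
Let $r=r_\tau$ be the least positive rank in $\bar\Gamma_\tau$, and let $\mathcal M_\tau$ be the set of its elements of rank $r$. By compactness, the nonzero singular values of an element of $\mathcal M_\tau$ are uniformly comparable.

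**Lemma 2.5.** *If $y\in\operatorname{supp}\Sigma$, then $S_\tau(y)\ne0$ for at most one $\tau$, and then $S_\tau(y)\in\mathcal M_\tau$. If $0<b<\alpha$ and $S_i$ is a block not of type $\tau$, the sequences*
$$\mathbb E\|S_\tau(\Pi_n)\|^{\alpha-b}\|S_i(\Pi_n)\|^b,\qquad \mathbb E\|S_\tau(\Pi_n)\|^{\alpha-b}\|{\wedge}^{r+1}S_\tau(\Pi_n)\|^{b/(r+1)}$$
*decay exponentially.*

*Proof.* Apply Lemma 2.3(a) to the module on which $S$ acts. Suppose that $v$ and $v'$ are nonzero vectors in the images of $S_i(y)$ and $S_j(y)$. Then $|gv|\asymp|gv'|$ on $\Gamma$. The orbits of $v$ and $v'$ span their blocks, so $S_i$ and $S_j$ have the same type.

If $S_\tau(y)\neq0$ and $z\in\mathcal M_\tau$, then (2.4) and Lemma 2.3(a) give $\operatorname{rank}S_\tau(y)\le\operatorname{rank}z$. This proves the first assertion.

It follows that both expectations tend to $0$ when $\Pi_n$ is replaced by $G_t$. So each sequence has a term smaller than $1$. Both sequences are submultiplicative, so they decay exponentially. ∎

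## 3. Mixed moments

**Lemma 3.1.** *In the non-resonant case, $\sup_n\mathbb E\,s(\Pi_n)^{\alpha-\gamma}\|\Pi_n\|^\gamma<\infty$.*

*Proof.* It suffices to treat $\|S_\tau\|$ in place of $s$. Use the path expansion, the subadditivity of $x^\gamma$, and the submultiplicativity of $\|S_\tau\|$. A stay of length $m$ in block $i$ contributes a factor $\mathbb E\|S_\tau(\Pi_m)\|^{\alpha-\gamma}\|S_i(\Pi_m)\|^\gamma$. This factor is bounded, and it decays exponentially unless $i$ has type $\tau$. A path meets at most one block of type $\tau$. So the sum over the lengths of the stays, whose total is fixed, is bounded. ∎

**Lemma 3.2.** *Let $a=\alpha-2>0$.*

*(a) Fix $y\in\mathcal M_\tau$. For $\psi$ in a dense subspace of the continuous $a$-homogeneous functions on $\mathcal M_\tau\cup\{0\}$, the tensor $\mathbb E[\psi(S_\tau(G_t)y)\,G_t\otimes G_t]$ equals a polynomial in $t$ plus $o(1)$.*

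*(b) If $\mathcal I$ is an ideal, $j\ge1$ and $\mathbb E\,s(G_t)^a|G_t|_{\mathcal I}^2=o(t^j)$, then $\mathcal G_j\subset\mathcal I$.*

*Proof.* Write $\hat g=S_\tau(g)$. Let $\mathbb X$ be the compact set of images of elements of $\mathcal M_\tau$. For $E\in\mathbb X$, let $p_E$ be the orthogonal projection onto $E$, and let $\omega_E$ be a unit vector of $\wedge^rE$. The metric $d(E,E')=|\omega_E\wedge\omega_{E'}|$ is equivalent to $\|p_E-p_{E'}\|$.

Fix $k\ge0$ and put
$$J(z)=\|{\wedge}^rz\|^{(a-k)/r}z^{\otimes k},\qquad J(0)=0,\qquad c(g,E)=J(\hat gp_E).$$
Then $c(g'g,E)=c(g',\hat gE)c(g,E)$, where terms with $\hat gE=0$ are read as zero. The map $\hat gp_E$ either is zero or has $r$ uniformly comparable nonzero singular values. On such maps $J$ is $a$-homogeneous, and it is Lipschitz on those of norm one. So for small $\eta>0$,
$$\|c(g,E)\|\le C|\hat g\omega_E|^{a/r},\qquad\|c(g,E)-c(g,E')\|\le C\|\hat g\|^ad(E,E')^\eta .$$
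If $0<|\hat g\omega_E|\le|\hat g\omega_{E'}|$, then
$$d(\hat gE,\hat gE')\le\|\hat g\|^{r-1}\|{\wedge}^{r+1}\hat g\|\,|\hat g\omega_E|^{-2}d(E,E').$$
For $2r\eta<a$ this gives
$$d(\hat gE,\hat gE')^\eta\|c(g,E)\|\le C\|\hat g\|^{a-(r+1)\eta}\|{\wedge}^{r+1}\hat g\|^\eta d(E,E')^\eta .$$

On $\eta$-Hölder functions on $\mathbb X$ with values in complex row vectors, define
$$L\Phi(E)=\mathbb E\big[\Phi(\hat AE)\,(c(A,E)\otimes A\otimes A)\big].$$
This operator is bounded and block triangular. Its diagonal blocks $L_{ij}$ have $S_i(A)\otimes S_j(A)$ in place of $A\otimes A$. Combine the preceding bounds with Hölder's inequality (exponents $\alpha/a,\alpha,\alpha$) and Lemmas 2.1 and 2.5. We get
$$\|L_{ij}^n\Phi\|_\infty\le C\|\Phi\|_\infty,\qquad[L_{ij}^n\Phi]_\eta\le Ce^{-cn}[\Phi]_\eta+C\|\Phi\|_\infty .$$
By the theorem of Ionescu Tulcea–Marinescu and Hennion [10], these inequalities imply that $L_{ij}$ has spectral radius at most $1$ and essential spectral radius less than $1$. By triangularity, the same holds for $L$.

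Apply $L^n$ to constant functions and evaluate at the image of $y$. This gives
$$\mathbb E[J(\hat\Pi_ny)\otimes\Pi_n\otimes\Pi_n]=\sum_\zeta\zeta^nq_\zeta(n)+O(e^{-cn}),\tag{3.1}$$
with finitely many $\zeta$ of modulus $1$ and polynomials $q_\zeta$. Replacing $n$ by $N_t$ and averaging leaves a polynomial of degree $\deg q_1$, plus $o(1)$. By Stone–Weierstrass, the entries of $J$, as $k$ varies, span a dense subspace. This proves (a).

For (b), Lemmas 2.2 and 2.5 show that the images of finitely many $y\in\mathcal M_\tau$ span the space on which $S_\tau$ acts. Taking $k=0$, we see that $\mathbb E\,s(\Pi_n)^a|\Pi_n|^2_{\mathcal I}$ is comparable to a nonnegative sequence of the form (3.1).

If all its $q_\zeta$ vanish, we are done. Otherwise let $D$ be their largest degree. The coefficient of $n^D$ is a nonzero, nonnegative trigonometric polynomial in $n$, so it has positive mean. Hence $\deg q_1=D$, and the hypothesis forces $D\le j-1$. ∎

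**Lemma 3.3.** *If $b\ge0$ and $\mathbb E\,s(\Pi_n)^{\alpha-\gamma}|\Pi_n|_{\mathcal I}^\gamma=O(n^b)$, then $\mathbb E|\Pi_n|_{\mathcal J}^{\alpha-\gamma}|\Pi_n|_{\mathcal I}^\gamma=O(n^b)$.*

*Proof.* By (2.3),
$$|\Pi_n|_{\mathcal J}^{\alpha-\gamma}\le C\sum_{p+q\le n}\big[(1+p)^2(1+q)^2\xi_p\,s(A_{n-p}\cdots A_{q+1})\,\xi_q'\big]^{\alpha-\gamma}.$$
In each term, split $|\Pi_n|_{\mathcal I}$ into the same three independent pieces. By Hölder's inequality, the two outer pieces contribute $O(e^{-c(p+q)})$. ∎

## 4. The scaling limit

From now on, assume the hypotheses of Theorem 2.

Let $\mathcal A_w$ be the sum of all products of generators of total weight at least $w$, with $\mathcal A_0=\mathcal A$. Define $\mathcal A_{>w}$ similarly. Then $\mathcal A_w\mathcal A_{w'}\subset\mathcal A_{w+w'}$ and $\mathcal A_{>0}=\mathcal A_{1/\alpha}=\mathcal J$.

Choose complements $\mathcal A_w=V_w\oplus\mathcal A_{>w}$ with $I\in V_0$. Choose a Euclidean norm for which the $V_w$ are orthogonal and $|I|=1$. Write $x^w$ for the $V_w$-component of $x$, and put
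$$\delta_tx=\sum_wt^{-w}x^w,\qquad x\cdot_ty=\delta_t(\delta_t^{-1}x\;\delta_t^{-1}y).$$
As $t\to\infty$, the product $\cdot_t$ converges to the graded product $*$, given by $x^w*y^{w'}=(x^wy^{w'})^{w+w'}$. The $\delta_t$ are automorphisms of $*$. We identify $(V_0,*)$ with $\mathcal B$.

Put $w_*=0$ in the non-resonant case and $w_*=\lfloor2w\rfloor/2$ in the resonant case. For $w>0$,
$$\mathbb E|G_t^0|^{\alpha-\gamma}|G_t^w|^\gamma\le C(1+t)^{\gamma w_*}.\tag{4.1}$$
In the non-resonant case this follows from Lemmas 3.1 and 3.3. In the resonant case use $\mathcal G_{\lfloor2w\rfloor+1}\subset\mathcal A_{>w}$, Hölder's inequality and Lemma 3.3.

**Proposition 4.1.** *The $\alpha$-law of $Z_t=\delta_tG_t$ converges to that of some $Z$. For each $w>0$, the support of $Z^w$ spans $V_w$. In particular $\mathbb E|G_t|^\alpha\sim ct^\beta$ with $c>0$.*

*Proof.* We use induction over the finitely many $w$ with $V_w\ne0$, working modulo $\mathcal A_{>w}$. For $w=0$, Lemmas 2.1 and 2.2 give $Z^0\simeq\Sigma\not\simeq0$. Let $w>0$, and put $F_t=G_t^w$ and $m(t)=\mathbb E|F_t|^\alpha$.

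**Step 1: a recursive bound.** Write $G_{Kt}$ as a product of $K$ independent copies $G_{t,j}$ of $G_t$. Then $F_{Kt}$ is the sum of the terms
$$u_j=G_{t,1}^0*\cdots*G^w_{t,j}*\cdots*G_{t,K}^0,\qquad 1\le j\le K,$$
and a remainder. The remainder is multilinear in components of weights less than $w$, with total weight at most $w$. By induction its $\alpha$-th moment is at most $C_Kt^{\alpha w}$ for $t\ge1$.

We have $\mathbb E|u_j|^\alpha\le Cm(t)$ with $C$ independent of $K$. Also
$$\Big|\sum_ju_j\Big|^\alpha\le\sum_j|u_j|^\alpha+C_K\sum_{j\ne k}|u_j|^{\alpha-\gamma}|u_k|^\gamma .$$
By independence, Hölder's inequality and (4.1), each cross term has mean at most $C_Km(t)^{1-\gamma/\alpha}(1+t)^{\gamma w_*}$. Young's inequality now gives
$$m(Kt)\le C_1Km(t)+C_Kt^{\alpha w}\qquad(t\ge1),$$
with $C_1$ independent of $K$. Take $K$ large. If $\alpha w>1$, we get $m(t)=O(t^{\alpha w})$. If $\alpha w=1$, we get $m(t)=O(t^{1+\eta})$ for every $\eta>0$.

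**Step 2: convergence for $w=1/\alpha$.** Here $w_*=0$. For Hölder $f\in C_\alpha(V_w)$, put
$$h(x)=\mathbb Ef(\Sigma*x*\Sigma'),\qquad b_f(t)=\mathbb Eh(F_t).$$
The function $h$ is Hölder, so
$$|h(x+y)-h(x)-h(y)|\le C(|x|^{\alpha-\gamma}|y|^\gamma+|y|^{\alpha-\gamma}|x|^\gamma).$$
Write $F_{t+u}=F_t*G_u'^0+G_t^0*F'_u+O(|G_t^0||G_u'^0|)$. The invariance of $\Sigma$ and the cross-term bound of Step 1 give
$$|b_f(t+u)-b_f(t)-b_f(u)|\le C(1+m(t)+m(u))^{1-\gamma/\alpha}.$$
The right side is $O((1+t+u)^{1-\eta})$ for some $\eta>0$. So $\lim_k2^{-k}b_f(2^kt)$ exists, and it is additive and locally bounded in $t$. It therefore equals $c_ft$ for a constant $c_f$, and
$$|b_f(t)-c_ft|\le C\sum_{k\ge0}2^{-k}(1+m(2^kt))^{1-\gamma/\alpha}=o(t).\tag{4.2}$$

For fixed $u$, write $F_{t+2u}$ as $G_u'^0*F_t*G_u''^0$ plus a term bounded in $L^\alpha$ uniformly in $t$. As $u\to\infty$, the function $\mathbb Ef(G_u'^0*x*G_u''^0)$ converges to $h(x)$ uniformly on the sphere. Taking $f_0=|\cdot|^\alpha$ and $u$ large gives
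$$m(t+2u)\le2b_{f_0}(t)+\tfrac12m(t)+C.\tag{4.3}$$
Hence $m(t)=O(t)$. The same comparison, with $u\to\infty$, then gives $\mathbb Ef(F_t)/t\to c_f$. So $Z_t^w$ converges.

By (4.1), the components $Y^0$ and $Y^w$ of any joint limit point $Y$ are never both nonzero. So the joint $\alpha$-law is determined by its two marginals, and it converges.

**Step 3: convergence for $w>1/\alpha$.** By Step 1, $(Z_t)_{t\geq1}$ is bounded in $L^\alpha$. Let $\mathcal L$ be its set of limit points. By (2.2), each $Y\in\mathcal L$ satisfies
$$Y\simeq A^0*Y\simeq Y*A^0,\qquad\text{and hence}\qquad Y\simeq\Sigma*Y\simeq Y*\Sigma.\tag{4.4}$$
This also holds for the limit in Step 2.

Given $Y\in\mathcal L$ and $K$, pass to a subsequence along which $Z_{t/K}\Rightarrow\tilde Y\in\mathcal L$. Then
$$Y\simeq\delta_K(\tilde Y_1*\cdots*\tilde Y_K).$$
Let $\hat Y$ be $\tilde Y$ with its weight-$w$ component set to zero on the event $\{\tilde Y^0=0\}$.

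Replacing every $\tilde Y_j$ by $\hat Y_j$ changes the product by a sum of $K$ terms, each uniformly bounded in $L^\alpha$. The $j$-th term vanishes unless $j$ is the only index with $\tilde Y_j^0=0$. So these terms have disjoint supports, and
$$\mathbb E\big|\delta_K(\tilde Y_1*\cdots*\tilde Y_K)-\delta_K(\hat Y_1*\cdots*\hat Y_K)\big|^\alpha\le CK^{1-\alpha w}.\tag{4.5}$$

By (4.1), on $\{\tilde Y^0\ne0\}$ every component of weight $w'>w'_*$ vanishes. If $w>w_*$, it follows that $\hat Y^w=0$. The $\alpha$-law of $\hat Y$ is then determined by the induction hypothesis. Letting $K\to\infty$ in (4.5) shows that $\mathcal L$ is a single point.

It remains to treat $w=w_*$, which occurs only in the resonant case, where $\alpha>2$. We claim that for $\psi\in C_{\alpha-2}(V_0)$,
$$\mathbb E[\psi(Y^0)\,Y\otimes Y]\quad\text{is the same for all }Y\in\mathcal L.\tag{4.6}$$
By (4.4), we may replace $Y$ by $\Sigma_1*Y*\Sigma_2*\Sigma_3$ and condition on the values $x_i$ of the $\Sigma_i$. Since $\mathcal K\mathcal R\mathcal K=0$ in $\mathcal B$, the element $x_1Y^0x_2x_3$ is a linear function of $S(Y^0)S(x_2)$. By Lemma 2.5, it therefore suffices to consider $\mathbb E[\psi(S_\tau(Y^0)y)\,Y\otimes Y]$, with $\psi$ and $y$ as in Lemma 3.2(a). Each entry of this tensor is a finite subsequential limit of $t^{-w_1-w_2}q(t)+o(1)$, where $q$ is a polynomial. Such a function then converges. This proves (4.6).

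Now let $Y,Y'\in\mathcal L$, with associated $\hat Y,\hat Y'$, and let $f\in C_\alpha$ be smooth away from $0$. In $\mathbb Ef(\delta_K(\hat Y_1*\cdots*\hat Y_K))$, replace the $\hat Y_j$ by the $\hat Y_j'$ one at a time. The $j$-th change is $\mathbb E\phi_j(\delta_K\hat Y)-\mathbb E\phi_j(\delta_K\hat Y')$, where
$$\phi_j(y)=\mathbb Ef(L_j*y*R_j)$$
and $L_j,R_j$ are the images under $\delta_K$ of the partial products on either side.

These are uniformly bounded in $L^\alpha$. Indeed, for $k\le K$ we have $\delta_k(\tilde Y_1*\cdots*\tilde Y_k)\in\mathcal L$, the bound (4.5) holds with $k$ in place of $K$, and $\delta_{K/k}$ is a contraction. So $\phi_j$ is $C^2$, and $D^2\phi_j$ is uniformly $\eta$-Hölder on bounded sets, with $\eta=\min(1,\alpha-2)$.

On $\{y^0=0\}$, the $\alpha$-laws of $\hat Y$ and $\hat Y'$ agree by induction. On $\{y^0\ne0\}$, the components of weight in $(0,\frac12)$ vanish, so $|\delta_Ky-y^0|\le K^{-1/2}|y|$. There we expand $\phi_j(\delta_Ky)$ to second order at $y^0$.

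By Euler's identity, each term of the Taylor polynomial is a linear combination of entries of tensors $\psi(y^0)\,y\otimes y$ with $\psi\in C_{\alpha-2}(V_0)$. So the expectations of these terms agree, by (4.6). The remainder is $O(K^{-1-\eta/2}|y|^\alpha)$. Sum over $j$, use (4.5), and let $K\to\infty$. We obtain $\mathbb Ef(Y)=\mathbb Ef(Y')$.

**Step 4: the limit spans.** Let $W\subset V_w$ be the span of $\operatorname{supp}Z^w$. By (4.4), $\mathcal I=W\oplus\mathcal A_{>w}$ is an ideal. Moreover $\mathbb E|G_t|^\alpha_{\mathcal I}=o(t^{\alpha w})$. We must show that $\mathcal I$ contains every product of generators of total weight $w$. There are three cases.

*Two or more factors.* For $u>0$ we have $\delta_{1/(1+u)}Z\simeq Z*\delta_{1/u}Z'$. Hence
$$\sum_{w_1+w_2=w}u^{w_2}Z^{w_1}*Z'^{w_2}\in W\quad\text{a.s.}$$
Varying $u$ shows that each term lies in $W$. By induction, $V_{w_1}*V_{w_2}\subset W$ whenever $w_1,w_2>0$ and $w_1+w_2=w$.

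*The single generator $\mathcal G_j$, with $j=2w$.* Hölder's inequality gives $\mathbb E\,s(G_t)^{\alpha-2}|G_t|_{\mathcal I}^2=o(t^j)$. Apply Lemma 3.2(b).

*The single generator $\mathcal J$, with $w=1/\alpha$.* Repeat Step 2 in $V_w/W$. Now $m(t)=o(t)$, so $c_{f_0}=0$. Put $\bar m(t)=1+\sup_{u\le t}m(u)$ and $q=1-\gamma/\alpha$. By (4.2) and (4.3),
$$\bar m(t)\le C\sum_{k\ge0}2^{-k}\bar m(2^kt)^q.$$
So $M_\theta=\sup_t\bar m(t)/(1+t)^\theta$ satisfies $M_{q\theta}\le CM_\theta^q$ for $0<\theta\le1$, with $C$ independent of $\theta$. Iterating from $\theta=1$ shows that $M_{q^k}$ is bounded in $k$. Hence $m$ is bounded. So $\mathcal A/\mathcal I$ is a bounded module, and Lemma 2.4 gives $\mathcal J\subset\mathcal I$. ∎

## 5. A Choquet–Deny theorem

**Proposition 5.1.** *Assume that the system is non-arithmetic, and let $V$ be a $\mathcal B$-module. Let $\Lambda$ be a measure on $V\setminus\{0\}$ with $\Lambda(|v|>x)\le Cx^{-\alpha}$ for all $x>0$. Suppose that $\int\mathbb E\phi(Av)\,d\Lambda=\int\phi\,d\Lambda$ for all $\phi\in C_c(V\setminus\{0\})$. Then $\Lambda$ is homogeneous of order $-\alpha$.*

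*Proof.* For Lipschitz $\phi\in C_c(V\setminus\{0\})$ and $x\in\mathcal B$, put $H(x)=\int\phi(xv)\,\Lambda(dv)$. Then $H(0)=0$ and $\mathbb EH(xA)=H(x)$. The tail bound on $\Lambda$ gives (2.1) for $H$.

Let $\mathcal C$ be the set of all functions with these three properties, with the same constant in (2.1). It is compact for locally uniform convergence. It is stable under $H\mapsto-H$ and under $H\mapsto H_\lambda=\lambda^{-\alpha}H(\lambda\,\cdot)$. It suffices to show that $H_\lambda\le H$ for all $H\in\mathcal C$ and $\lambda>0$.

Put $e(x)=\mathbb E|x\Sigma|^\alpha$. Letting $t\to\infty$ in $H(x)=\mathbb EH(xG_t)$ gives
$$|H(x)-H(x')|\le Ce(x-x')^{\gamma/\alpha}(e(x)+e(x'))^{1-\gamma/\alpha}.$$
So $|H|\le Ce$. Both $H$ and $e$ are functions on the quotient $Q=\mathcal B/\{x:x\mathcal K=0\}$, and $e>0$ on $Q\setminus\{0\}$.

Fix $\lambda$. By compactness and dilation invariance, the supremum $\Delta$ of $(H_\lambda-H)(x)/e(x)$ over $H\in\mathcal C$ and $x\in Q\setminus\{0\}$ is attained, say at $(H,x_0)$. The function $\Delta e-(H_\lambda-H)$ is nonnegative and harmonic, and it vanishes at $x_0$. Hence
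$$H_\lambda-H=\Delta e\quad\text{on }x_0\Gamma.\tag{5.1}$$

Since $\mathbb Ee(x_0\Sigma_1\Sigma_2\Sigma_3)=e(x_0)>0$, there are $y_i\in\operatorname{supp}\Sigma$ with $x_0y_1y_2y_3\ne0$ in $Q$. Now $y_1\mathcal Ry_3=0$ in $\mathcal B$. So by Lemma 2.5,
$$x_0y_1y_2\,g\,y_3=\ell(S_\tau(g))\qquad(g\in\mathcal A)$$
for some type $\tau$ and some nonzero linear map $\ell:S_\tau(\mathcal A)\to Q$.

Fix $k$. Let $\mathcal D$ be the set of $(\lambda_0,\dots,\lambda_k)\in(0,\infty)^{k+1}$ such that, for some $z\ne0$, the tuple $(\lambda_0z,\dots,\lambda_kz)$ is a limit of tuples $c\,(S_\tau(g_0),\dots,S_\tau(g_k))$ with $c>0$ and $g_j\in\Gamma$.

The set $\mathcal D$ is closed, and by (2.4) it is stable under coordinatewise products. If $\mu$ is a $\tau$-ratio, $\mathcal D$ contains all tuples with entries in $\{1,\mu\}$ and all tuples with entries in $\{1,\mu^{-1}\}$. By non-arithmeticity, $(1,\lambda,\dots,\lambda^k)\in\mathcal D$.

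The corresponding $z$ is nonzero in every block, so the ideal it generates is the whole semisimple algebra $S_\tau(\mathcal A)$. After multiplying on both sides by elements of $S_\tau(\Gamma)$, we may assume that $x=\ell(z)\ne0$. Approximating the $y_i$ by multiples of elements of $\Gamma$, we find $c_n>0$ and $x_{n,j}\in x_0\Gamma$ with $x_{n,j}/c_n\to\lambda^jx$ for $0\le j\le k$.

Let $H'$ be a limit point of $H_{c_n}$. By (5.1), the function $H'/e$ increases by $\Delta$ from $\lambda^jx$ to $\lambda^{j+1}x$ for each $j\le k$. So $k\Delta\le2C$. As $k$ is arbitrary, $\Delta\le0$. ∎

## 6. Proof of Theorem 2

In this section $n\to\infty$ is a real parameter. On $\mathcal A$ put
$$P_nf(v)=\mathbb Ef(\delta_nA\cdot_nv),\qquad Pf(v)=\mathbb Ef(A^0*v),\qquad\mathcal Ef(v)=\mathbb Ef(\Sigma*v).$$
Let $\dot P_n$ and $\dot P$ be $P_n$ and $P$ with the extra factor $\log(|v'|/|v|)$ inside the expectation, where $v'$ is the argument of $f$. Terms with $v'=0$ are zero. On $C_\alpha(\mathcal A)$ we have $P_n\to P$ and $\dot P_n\to\dot P$ strongly.

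By Proposition 4.1, the operators $T_u^n=e^{un(P_n-1)}$ have norm at most $C(1+u)^\beta$. For $u>0$ they converge strongly to
$$T_uf(v)=\mathbb Ef(\delta_{1/u}Z*v).$$
Moreover $T_u\to\mathcal E$ strongly as $u\downarrow0$.

Put $f_0=|\cdot|^\alpha$ and
$$U_n(f,\chi)=\sum_{p\ge0}\mathbb E\,f(\delta_n\Pi_p)\chi(\log|\delta_n\Pi_p|)=\int_0^\infty\mathbb E\,f(\delta_nG_t)\chi(\log|\delta_nG_t|)\,dt .$$

**Step 1: the macroscopic limit.** Interpolating between the moments of order $\alpha/2$ and $\alpha$ gives
$$\mathbb E|\delta_nG_{un}|^{\alpha-1/n}\le C(1+u)^\beta e^{-cu},\qquad\text{so}\qquad U_n(f_0,e^{-y/n})\le Cn.\tag{6.1}$$
We claim that for $f\ge0$ in $C_\alpha$, the finite measures $\chi\mapsto n^{-1}U_n(f,e^{-y/n}\chi(y/n))$ converge weakly to a measure $\mu_f$.

Their Fourier transform at $\xi$ is
$$\int_0^\infty\big[e^{un(P_n-1)+uQ_n}f\big](I)\,du.$$
Here $z=i\xi-1$, and $Q_n$ is $P_n$ with the extra factor $n((|v'|/|v|)^{z/n}-1)$. The $Q_n$ are uniformly bounded and converge strongly to $z\dot P$. So the perturbation series
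$$\sum_{k\geq0}\int_{u_0+\dots+u_k=u}T^n_{u_0}Q_nT^n_{u_1}\cdots Q_nT^n_{u_k}f$$
for the integrand converges term by term, and its limit is continuous in $\xi$. Now use (6.1), dominated convergence and Lévy's continuity theorem. We extend $\mu_f$ linearly in $f$.

**Step 2: a decomposition of test functions.** Let $\mathcal H=\ker(P-1)$, which is the range of $\mathcal E$. We claim that $\mathcal E\dot P$ is invertible on $\mathcal H$. For $0\le h\in\mathcal H$ and $|v|=1$,
$$\frac1t\,\mathbb E\,h(G_t^0*v)\log|G_t^0*v|=\frac1t\int_0^te^{u(P-1)}\dot Ph(v)\,du\longrightarrow\mathcal E\dot Ph(v).$$
We have $\mathbb E|G_t|^{\alpha/2}\le Ce^{-ct}$ and $\mathbb E|G_t|^{\alpha+\varepsilon_0}\le Ce^{Ct}$. So there are $0<c_1<c_2$ such that truncating the logarithm to $[c_1t,c_2t]$ changes the left side by $o(1)$. Hence
$$c_1h\le\mathcal E\dot Ph\le c_2h .$$
On $\mathcal H$, the norm $\inf\{b:|h|\le b\,\mathcal Ef_0\}$ is equivalent to the original norm. In this norm, the positive operator $1-\mathcal E\dot P/c_2$ has norm at most $1-c_1/c_2$. This proves the claim.

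Let $f\in C_\alpha$ and $\varepsilon>0$. Choose $h\in\mathcal H$ with $\mathcal E\dot Ph=\mathcal Ef$. The kernel of $\mathcal E$ is the closure of the range of $P-1$. So there is $k\in C_\alpha$ with $\|f-\dot Ph-(P-1)k\|<\varepsilon/2$. Put $h_n=u^{-1}\int_0^uT^n_{u'}h\,du'$, with $u>0$ small and fixed. For large $n$,
$$\|f-\dot P_nh_n-(P_n-1)k\|\le\varepsilon .\tag{6.2}$$
Both $h_n$ and $f_n:=n(P_n-1)h_n=(T_u^nh-h)/u$ converge in $C_\alpha$.

**Step 3: from macroscopic to local.** For small $\theta>0$ and $y_0\in\mathbb R$, put
$$\chi_\theta(y)=\tfrac\theta2e^{-\theta|y|},\qquad\chi=\chi_\theta(\cdot-y_0),\qquad\Psi(y)=\int_y^\infty\chi .$$
Then
$$|\chi(y+z)-\chi(y)|+|\Psi(y+z)-\Psi(y)+z\chi(y)|\le\theta(|z|+z^2)e^{\theta|z|}\chi(y).$$
Let $\phi(v)=k(v)\chi(\log|v|)-h_n(v)\Psi(\log|v|)$. By (6.2) and (H1),
$$\big|(P_n-1)\phi-f\chi+n^{-1}f_n\Psi\big|\le(\varepsilon+C_\varepsilon\theta)f_0\chi ,$$
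where $\chi$ and $\Psi$ are evaluated at $\log|v|$.

For $n\ge1/\theta$ we have $\chi(y),\Psi(y)\le e^{(y_0-y)/n}$. By (6.1), the series $\sum_p\mathbb E[(P_n-1)\phi](\delta_n\Pi_p)$ therefore converges absolutely, and it telescopes to $-\phi(I)$. Hence
$$\big|U_n(f,\chi)-h_n(I)\Psi(0)-n^{-1}U_n(f_n,\Psi)\big|\le(\varepsilon+C_\varepsilon\theta)\big(1+U_n(f_0,\chi)\big).\tag{6.3}$$

First take $f=f_0$, $\varepsilon=1/4$ and $\theta$ small. Then (6.1) and (6.3) give, for all large $n$ and all $y_0$,
$$U_n(f_0,\mathbf 1_{[y_0,y_0+1]})\le C(1+e^{y_0/n}).\tag{6.4}$$
In particular the measures $\mu_f$ have no atoms.

Now take $y_0=y_n:=n-\bar w\log n$. By Step 1, the expression $h_n(I)\Psi(0)+n^{-1}U_n(f_n,\Psi)$ converges to
$$\lim_n h_n(I)+\int_{-\infty}^1e^y\,\mu_{\lim f_n}(dy),$$
which does not depend on $\theta$. By (6.4), $\limsup_nU_n(f_0,\chi)$ is bounded uniformly in $\theta$. Let $n\to\infty$, then $\theta\to0$, then $\varepsilon\to0$ in (6.3). We obtain a number $\mathfrak m(f)$ such that
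$$\lim_{\theta\to0}\limsup_{n\to\infty}\big|U_n(f,\chi_\theta(\cdot-y_n))-\mathfrak m(f)\big|=0.\tag{6.5}$$

**Step 4: convergence.** On $\mathcal A\setminus\{0\}$, define
$$\Lambda_n=e^{\alpha y_n}\sum_{p\ge0}\mathbb P(e^{-y_n}\delta_n\Pi_p\in\cdot).$$
By (6.4), $\Lambda_n(e^y\le|v|\le e^{y+1})\le Ce^{-\alpha y}(1+e^{y/n})$. So the $\Lambda_n$ are vaguely relatively compact. Along a subsequence with limit $\Lambda$, we have $\Lambda_n(g_n)\to\Lambda(g)$ whenever $g_n\to g$ locally uniformly and the $g_n$ are admissible with common constants.

For $\phi\in C_c(\mathcal A\setminus\{0\})$ and large $n$ we have $\Lambda_n(P_n\phi)=\Lambda_n(\phi)$. Hence $\Lambda(P\phi)=\Lambda(\phi)$.

In the non-arithmetic case, Proposition 5.1, applied to the $\mathcal B$-module $(\mathcal A,*)$, shows that $\Lambda$ is homogeneous. Then $\int f(v)\chi_\theta(\log|v|)\,d\Lambda$ does not depend on $\theta$. By (6.5) it equals $\mathfrak m(f)$. This determines $\Lambda$, so $\Lambda_n\to\Lambda$.

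The contractions $D_n=n^{-\bar w}\delta_n^{-1}$ converge to the projection $D$ onto $V_{\bar w}$. For $x=e^n$,
$$x^\alpha(\log x)^{-\beta}\sum_{p\ge0}\mathbb Eg(\Pi_p/x)=\Lambda_n(g\circ D_n).$$
This proves the convergence in Theorem 2, with $\Lambda_*$ the image of $\Lambda$ under $D$, restricted to $\mathcal A\setminus\{0\}$. It also proves the upper bound on $R$, without using non-arithmeticity.

**Step 5: the lower bound.** We do not assume non-arithmeticity here. Put $\rho(y)=e^{\alpha y}y^{-\beta}R(e^y)\mathbf 1_{y\ge1}$, a bounded function. Along a subsequence with $\Lambda_n\to\Lambda$, we have $\rho(n+y)\to e^{\alpha y}\Lambda(|Dv|>e^y)$ for almost every $y$. By Fubini's theorem,
$$\alpha\int e^{\alpha y}\Lambda(|Dv|>e^y)\chi_\theta(y)\,dy=\int|Dv|^\alpha\chi_\theta(\log|v|)\,d\Lambda+O(\theta).$$
So (6.5) gives, with $c_0=\mathfrak m(|D\cdot|^\alpha)/\alpha$,
$$\lim_{\theta\to0}\limsup_{n\to\infty}\Big|\int\rho(n+y)\chi_\theta(y)\,dy-c_0\Big|=0.$$
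If $c_0=0$, then $\rho$ tends to $0$ in Cesàro mean. But for small $c>0$, Proposition 4.1 and the bound $\mathbb E|G_t|^{\alpha+\varepsilon_0}\le Ce^{Ct}$ give
$$\alpha\int_1^Yy^\beta\rho(y)\,dy\ge\int_0^{cY}\mathbb E\min(|G_t|,e^Y)^\alpha\,dt-C\ge c'Y^{\beta+1}$$
for large $Y$. So $c_0>0$.

Hence there is $M$ such that, for all large $n$, $\rho$ exceeds $c_0/4$ somewhere in $[n-M,n+M]$. Since $R$ is monotone, $\liminf_{y\to\infty}\rho(y)>0$. ∎

## 7. Proof of Theorem 1

Let $f$ be bounded, Lipschitz, and zero near the origin. With $X$ independent of $(A,B)$, put
$$g_f(M)=\mathbb E\big[f(M(AX+B))-f(MAX)\big].$$
Since $AX+B$ has the law of $X$, and $\Pi_p\to0$ in probability, a telescoping sum gives
$$\mathbb Ef(X/x)=\sum_{p\ge0}\mathbb Eg_f(\Pi_p/x).$$
For small $\eta>0$ we have $|f(u+b)-f(u)|\le C|b|^{2\eta}(|u|+|b|)^{\alpha-\eta}$. As $\mathbb E|X|^{\alpha-\eta}<\infty$, this gives $|g_f(M)|\le C|M|^{\alpha+\eta}$. Since $g_f$ is also bounded and continuous, it is admissible.

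The upper bound on $R$ now gives the upper bound in (a). In the non-arithmetic case, Theorem 2 shows that $x^\alpha(\log x)^{-\beta}\mathbb Ef(X/x)$ converges. By the upper bound no mass escapes to infinity, so the limit is given by a measure $\nu$. This measure is homogeneous because $g_{f(\lambda\cdot)}=g_f(\lambda\,\cdot)$.

For the lower bound, (H2) and compactness give $c>0$ such that
$$\mathbb P(|y+MX|>c|M|)\ge c\qquad\text{for all }y\in\mathbb R^d,\ M\ne0.$$
Let $M_p=A_1\cdots A_p$, and let $T$ be the first $p$ with $x<|M_p|\le Kx$. On $\{T<\infty\}$ we have $X=\sum_{p<T}M_pB_{p+1}+M_TX'$, where $X'$ is a copy of $X$ independent of the past. So $\mathbb P(|X|>cx)\ge c\,\mathbb P(T<\infty)$.

By the strong Markov property and submultiplicativity, $R(x)-R(Kx)\le\mathbb P(T<\infty)R(c'/K)$. Thus, using only (H1) and (H2),
$$R(x)-R(Kx)\le C_K\,\mathbb P(|X|>cx)\qquad(x>0,\ K>1).\tag{7.1}$$
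By Theorem 2 there is $K$ with $R(Kx)\le R(x)/2$ for all large $x$. This proves (a), and it shows that $\nu\ne0$.

Finally, $X_t-\Pi_tX_0$ and $\Pi_t$ are independent of $X_0$. So, given $|X_0|>x$, the vector $(X_0,\dots,X_t)/|X_0|$ converges in law to $(\Theta_0,\Pi_1\Theta_0,\dots,\Pi_t\Theta_0)$. By [2], this forward convergence, together with regular variation of $|X_0|$, is equivalent to joint regular variation. ∎

**Remark (single coordinates).** Let $u\ne0$, and pass to the quotient of $\mathbb R^d$ by the largest $\Gamma$-invariant subspace of $u^\perp$. Suppose that Theorem 1(b) applies to the quotient recursion, with exponents $\alpha_u$ and $\beta_u$. Then
$$\mathbb P(|\langle u,X\rangle|>x)\sim c\,x^{-\alpha_u}(\log x)^{\beta_u}\qquad\text{with }c>0.$$
Indeed, Fatou's lemma gives $\int\mathbb Ef(Av)\,d\nu\le\int f\,d\nu$ for $f\ge0$. So the support of $\nu$ spans a nonzero invariant subspace, which cannot lie in $u^\perp$. Under our hypotheses, this gives the asymptotics conjectured in [12] and identifies the slowly varying factors.

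## 8. Proof of Theorem 3

Fix $\alpha<q<2$ and put $M_k=2^{k!}$. Let $B$ be standard Gaussian and independent of
$$A=a\begin{pmatrix}1&0&u_1\\0&1&u_2\\0&0&1\end{pmatrix}.$$
The law of $(a,u_1,u_2)$ is as follows, with $k_0$ large.

* For each $k\ge k_0$, with probability $M_k^{\alpha-q}$, we have $a=1/M_k$. The $u_i$ with $i\equiv k\pmod 2$ equals $\pm M_k$ with a fair sign, and the other $u_i$ is zero.
* With the remaining probability, $u_1=u_2=0$ and $a$ is uniform on $(b/2,b)$, where $b$ is chosen so that $\mathbb Ea^\alpha=1$.

The matrices are bounded and invertible, and $\kappa(p)=\mathbb Ea^p$. So (H1), (H2) and non-arithmeticity hold.

For $i=1,2$, let $Y_i$ consist of coordinates $i$ and $3$ of $X$. It solves a $2\times2$ recursion with the same properties. The matrix products $\Pi_p^{(i)}$ of this recursion have norm comparable to $a_1\cdots a_p(1+|U_p^{(i)}|)$, where $U^{(i)}$ is the random walk with steps $u_i$.

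Uniformly in $\sigma\in[\alpha/2,\alpha)$,
$$\mathbb E|Y_i|^\sigma\asymp\sum_{p\geq0}\mathbb E\|\Pi^{(i)}_p\|^\sigma\asymp\sum_{p\geq0}(\mathbb Ea^\sigma)^p\,\mathbb E_\sigma(1+|U_p^{(i)}|)^\sigma .$$
Here $\mathbb E_\sigma$ refers to steps tilted by $a^\sigma/\mathbb Ea^\sigma$. The upper bound in the first comparison follows by conditioning on the matrices, since $B$ is Gaussian and $\sigma\le2$. The lower bound follows by integrating (7.1), with $K=2$, against $x^{\sigma-1}dx$.

Take $n=M_k^q$ and $\sigma=\alpha-1/n$. Then $1-\mathbb Ea^\sigma\asymp1/n$. The tilted probability of a step $\pm M_l$ is comparable to $M_l^{-q+1/n}$, which for $l=k$ is comparable to $1/n$.

Suppose first that $i\equiv k \pmod 2$. For $n\le p\le2n$, a step $\pm M_k$ occurs by time $p$ with tilted probability bounded below. By symmetry, the same is true of the event $|U_p^{(i)}|\ge M_k$. Hence
$$\mathbb E|Y_i|^\sigma\ge c\,n^{1+\alpha/q}.\tag{8.1}$$

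Suppose next that $i\not\equiv k \pmod 2$. Separate the steps with $l<k$ from those with $l>k$. By symmetry and $\sigma\le2$,
$$\mathbb E_\sigma|U_p^{(i)}|^\sigma\le C(pM_{k-1}^2)^{\sigma/2}+Cp\sum_{l>k}M_l^{\alpha-q}.$$
Now $M_{k-1}=n^{o(1)}$, and $M_{k+1}$ exceeds every fixed power of $n$ for large $k$. Hence
$$\mathbb E|Y_i|^\sigma\le n^{1+\alpha/2+o(1)}.\tag{8.2}$$

So as $\sigma\uparrow\alpha$, we have $\mathbb E|X|^\sigma\to\infty$, and the ratio $\mathbb E|Y_1|^\sigma/\mathbb E|Y_2|^\sigma$ has lower limit $0$ and upper limit $\infty$.

If $X$ were regularly varying, $\mathbb P(|Y_i|>x)/\mathbb P(|X|>x)$ would converge to constants $c_i$ with $c_1+c_2>0$. Integrating the tails would give $\mathbb E|Y_i|^\sigma/\mathbb E|X|^\sigma\to c_i$, a contradiction.

Finally, $\mathbb P(|Y_1|>x)\asymp x^{-\alpha}(\log x)^\beta$ would imply $\mathbb E|Y_1|^{\alpha-1/n}=n^{\max(1+\beta,0)+o(1)}$. This contradicts (8.1) and (8.2). ∎
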